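\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\vp}{\varepsilon}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the uniform approximation function of $L_p$\\
and the metric entropy of its subspaces of quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $1<p<\infty$, $p\ne2$. Let $U_p(n,K)$ be the least integer such that every
$n$-dimensional subspace of $L_p$ is fixed pointwise by an operator on $L_p$
of norm at most $K$ and rank at most $U_p(n,K)$. In 1992 Bourgain showed that this
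function is at most exponential and is not polynomially bounded, and he left its
order of growth open. We prove that $U_p(n,K)\ge\exp(n^{c})$ for large $n$, where
$c=c(p,K)>0$ and $c\to1$ as $K\to1$. The examples are spanned by Walsh functions.
The main step is to approximate the $N\times N$ identity matrix, in the norm of
factorization through $L_p$, by a matrix of rank $(\log N)^{O(1)}$. It also follows
that the $n$-dimensional subspaces of quotients of $L_p$ have Banach-Mazur
covering numbers at least $\exp\exp(n^c)$ at every fixed scale.
\end{abstract}

Let $1<p<\infty$ with $p\neq2$, and let $L_p=L_p[0,1]$, with real or complex scalars.
For $K\ge1$ we denote by $U_p(n,K)$ the least integer $R$ with the following
property: for every $n$-dimensional $E\subset L_p$ there is $T:L_p\to L_p$ such that
$$T_{|E}=Id_E,\qquad \|T\|\le K,\qquad {\rm rank}\,T\le R.$$
Pe\l czy\'nski and Rosenthal \cite{PR} showed that $U_p(n,K)$ is finite for $K>1$.
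This is the uniform approximation property of $L_p$.

Any such $E$ embeds almost isometrically in $\ell_p^m$ with $m$ polynomial in $n$
(see \cite{BLM}), and for some time $U_p$ was expected to be polynomial as well
(see \cite{FJS,JP}). Bourgain \cite{Bo} disproved this with translation invariant
subspaces on the Cantor group, and he gave an upper bound exponential in $n$.
He left the true behaviour open, and described the question as difficult even in the
translation invariant case. We prove in Theorem \ref{t1} that for every $K>1$
\begin{equation}\label{eq0}
0<\liminf_{n\to\infty}\frac{\log\log U_p(n,K)}{\log n}\le
\limsup_{n\to\infty}\frac{\log\log U_p(n,K)}{\log n}\le1 ,
\end{equation}
the new part being the first inequality. In \S\ref{s2} we show that the lower limit
tends to $1$ when $K\to1$. Thus no upper bound $\exp(n^{\alpha})$ with a fixed
$\alpha<1$ holds for all $K>1$.

We were led to this by a problem of Pisier \cite{P2} on the Banach-Mazur compactum
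$\mathcal B_n$. For $S\subset\mathcal B_n$ let $N(S,r)$ be the number of balls
of multiplicative radius $r$ needed to cover $S$. It is shown in \cite{P2} that
$\log\log N(\mathcal B_n,r)$ is of order $n$. Pisier asks for which Banach
spaces $X$ this drops to $o(n)$ on the class $S_n(X)$ of $n$-dimensional subspaces
of $X$, or on the class $SQ_n(X)$ of $n$-dimensional subspaces of quotients of $X$.
By \cite{BLM} we have $\log\log N(S_n(L_p),r)=O(\log n)$. We show in \S\ref{s3} that
$$\log\log N(SQ_n(L_p),r)\ge n^{c},$$
where $c=c(p,r)>0$ and $c\to1$ as $r\to1$. The same bound holds for every $X$ which,
for some $\vp>0$, fails type $2-\vp$ or cotype $2+\vp$. We also give a superreflexive
$X$ for which $\log\log N(S_n(X),r)$ is of order $n$ for every $r$. This answers
negatively the question in \cite{P2} whether finite cotype implies the $o(n)$ condition.

The lower bounds for $L_p$ rest on Theorem \ref{t2}, an approximation of the identity
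by matrices of small rank. Its proof combines analytic continuation, in a form
available only for $p\ne2$, with a construction from coding theory. We comment on
the role of that construction in \S\ref{s4}.

\begin{rem}
For $p=1$ and $p=\infty$, lower bounds of exponential type go back to \cite{FJS}.
To our knowledge no bound of the form $\exp(n^c)$ was known for any $1<p<\infty$.
The Schatten classes with $p\neq 2$ fail the uniform approximation property altogether
\cite{HX}.

Several of our tools are borrowed. The use of traces goes back to Enflo \cite{En},
and the submultiplicativity of the factorization norm to Herz \cite{He}.
Analyticity in a noise parameter is familiar from $K$-convexity \cite{P1}. We use
Shamir's secret sharing \cite{Sh} and the random curves of \cite{BF}. Recovering a
polynomial from its derivatives along a curve is the idea behind \cite{WY} and the
multiplicity codes of \cite{KSY}. Lemma \ref{lprod} is a quantitative form of the
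rigidity of contractions on $L_p$ known from \cite{An}, and Lemma \ref{lcount} is a
variant of the counting argument of \cite{P2}.
\end{rem}

\section{Approximating the identity by matrices of small rank}\label{s1}

Throughout, $p$ is fixed and $p'$ is its conjugate. Constants may depend on $p$.
Our main result is:

\begin{thm}\label{t1}
There is $c_p>0$ such that for any $K\ge1$ and any $n\ge n_0(p,K)$
$$U_p(n,K)\ge\exp\big(n^{c_p/\log(2K)}\big).$$
\end{thm}

Let $V$ be a finite set. For a matrix $M:V\times V\to\C$ we set
$$\gamma(M)=\inf\Big\{\max_v\|\alpha_v\|_{L_p(\mu)}\,\max_w\|\beta_w\|_{L_{p'}(\mu)}
\ \Big|\ M(v,w)=\int\alpha_v\beta_w\,d\mu\Big\},$$
where $\mu$ runs over positive measures on finite sets and the functions are complex
valued. Taking disjoint unions of measure spaces shows that $\gamma$ is a norm.

{\it Products and powers of matrices are always taken entrywise.} We write $\one$ for
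the matrix with all entries $1$, and $I$ for the usual identity matrix. Taking product
measures gives
$$\gamma(MM')\le\gamma(M)\gamma(M').$$
The norm $\gamma$ does not increase under pull-back, that is, when $M$ is replaced by
$[M(h(v),h(w))]$ for some map $h$.

A {\it partition matrix} is the indicator of an equivalence relation on $V$. It is
a pull-back of an identity matrix, so it has norm $1$. If $e_1,\dots,e_l$ are
partition matrices, then so is their product, and by telescoping we have for any $M$
\begin{equation}\label{tel}
\gamma\big(M(\one-e_1\cdots e_l)\big)\le\sum\nolimits_i\gamma\big(M(\one-e_i)\big).
\end{equation}

When $V$ is a vector space over $\F_2$, we identify a character $\chi$ with the rank
one matrix $[\chi(v+w)]$. A {\it kernel of size $\le n$} is a convex combination of at
most $n$ characters. It has diagonal $1$ and rank $\le n$. The size is subadditive
under convex combinations and submultiplicative under products, and it does not
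increase under linear pull-backs.

\begin{thm}\label{t2}
There is a constant $C_p$ such that for all $k\ge2$ and $0<\vp\le1/2$ there is a
kernel $G$ on $\F_2^k$ of size at most $k^{C_p\log(1/\vp)}$ with $\gamma(G-I)\le\vp$.
\end{thm}

The first lemma links the two theorems. We call a real matrix $G$
{\it $K$-admissible} if all its diagonal entries have the same value $\tau$ and
$$K\gamma(G-I)\le\tau-1/2.$$

\begin{lem}\label{ltrace}
Let $G$ be $K$-admissible, of rank $\le n$. If $T:\ell_p(V)\to\ell_p(V)$ has norm
$\le K$ and fixes the columns of $G$, then $|\tr T|\ge|V|/2$. Consequently
$U_p(n,K)\ge|V|/(2K)$.
\end{lem}

\begin{proof}
A real operator on $\ell_p(V)$ keeps its norm when complexified. Suppose that
$M(v,w)=\int\alpha_v\beta_w\,d\mu$. By H\"older's inequality
$$\Big|\sum_{v,w}T(w,v)M(v,w)\Big|
=\Big|\int\big\langle T((\alpha_v)_v),(\beta_w)_w\big\rangle\,d\mu\Big|
\le K\Big(\sum_v\|\alpha_v\|_p^p\Big)^{1/p}\Big(\sum_w\|\beta_w\|_{p'}^{p'}\Big)^{1/p'}.$$
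So the left side is at most $K|V|\gamma(M)$. For $M=G-I$ this reads
$\big|\tau|V|-\tr T\big|\le(\tau-1/2)|V|$, which gives the first assertion. The second
follows because $|\tr T|\le K\,{\rm rank}\,T$ and $\ell_p(V)$ is isometric to a
$1$-complemented subspace of $L_p$.
\end{proof}

The next lemma is the only place in this section where $p\ne2$ is used.

\begin{lem}\label{lroom}
There is $0<\rho<1$ with the following property. Let $e_i$ be partition matrices,
let $\pi_i>0$ with $\sum\pi_i=1$, and let $\lambda_i\in\C$ satisfy $\sum\lambda_i=1$
and $|\lambda_i-\pi_i|\le\rho\pi_i$. Then $\gamma(\sum\lambda_ie_i)\le1$.
\end{lem}

\begin{proof}
Write $\xi^\sharp=|\xi|^{p-2}\bar\xi$. Let $\xi_1$ take the values $2^{1/(p-1)},-1$
and let $\xi_2$ take the values $2,-1$, in both cases with probabilities $1/3,2/3$.
Normalize both variables in $L_p$. Since $p\ne2$ we have
$$\E\xi_1\ne0=\E\xi_1^\sharp,\qquad \E\xi_2=0\ne\E\xi_2^\sharp.$$
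Put $\rho=|\E\xi_1\,\E\xi_2^\sharp|/4$. Let $\xi$ be equal to $e^{i\theta}\xi_1$ or to
$\xi_2$, each with probability $1/2$. Then $\E|\xi|^p=1$, and $z=\E\xi\,\E\xi^\sharp$
runs over the circle $|z|=\rho$ as $\theta$ varies.

Given a partition matrix $e$, attach an independent copy of $\xi$ to each class, and
let $\alpha_v$ be the copy attached to the class of $v$. Then
$[\E\,\alpha_v\alpha_w^\sharp]=e+z(\one-e)$. By convexity,
$\gamma(e+z(\one-e))\le1$ for all $|z|\le\rho$. Finally, with $z_i=1-\lambda_i/\pi_i$
we have $\sum\lambda_ie_i=\sum\pi_i\big(e_i+z_i(\one-e_i)\big)$.
\end{proof}

We fix an integer $a\ge2+8/\rho$. In what follows $q$ is a power of $4$, larger than a
constant depending only on $p$. All finite fields are taken inside one algebraic
closure $\overline\F_2$.

Put $b=\sqrt q$ and choose $\iota\in\F_{q^2}\setminus\F_q$. To {\it share} a scalar
$x\in\F_{q^2}$, we choose $P\in\F_q[T]$ uniformly among the polynomials of degree
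$\le b$ with $P(\iota)=x$. The $q$ values $P(u)$, $u\in\F_q$, are the shares. By the
Chinese remainder theorem, any $b-1$ of them are independent and uniform in $\F_q$.
We now share each of the shares independently, and continue for $a$ rounds in all.
This gives a tree with root $x$ and leaves $\psi_u\in\F_q$, $u\in\F_q^a$. We claim:
\begin{equation}\label{priv}
\text{if $S\subset\F_q^a$ and $|S|<b^a$, the law of $(\psi_u)_{u\in S}$ does not
depend on $x$.}
\end{equation}
This follows by induction on the number of rounds, the case of zero rounds being
trivial. At most $b-1$ branches at the root contain $b^{a-1}$ or more points of $S$,
and the shares at the top of these branches are independent and uniform. In each other
branch, the law of the leaves in $S$ does not depend on the share at its top.

For a vector $x\in\F_{q^2}^L$ we do this independently in each coordinate. We then add
noise: independently, each coordinate of each leaf is kept with probability $1-1/q$,
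and otherwise is replaced by a uniformly chosen different element of $\F_q$. We denote
the resulting random vectors by
$$Z^x_u\in\F_q^L,\qquad u\in\F_q^a .$$
With high probability these vectors determine $x$. The next lemma says that the norm
$\gamma$ nevertheless hardly detects $x$.

\begin{lem}\label{lhide}
Let $(e_z)_{z\in\F_q^L}$ be any partition matrices on $V$. For all
$x,x'\in\F_{q^2}^L$,
$$\gamma\Big(\E\prod\nolimits_u e_{Z^x_u}-\E\prod\nolimits_u e_{Z^{x'}_u}\Big)
\le2L\exp(-q).$$
\end{lem}

\begin{proof}
It suffices to obtain the bound $2\exp(-q)$ when $x$ and $x'$ differ in one coordinate.
The other coordinates of the leaves have the same law in both cases, and we condition
on them. We are left with partition matrices $e_{u,c}$ ($c\in\F_q$) and with the leaves
$(\psi_u)$, $(\psi'_u)$ of two scalar sharings, taken before the noise. For
$\sigma\in\C$ put
$$B_u(c,\sigma)=\sigma e_{u,c}+\frac{1-\sigma}{q-1}\sum_{c'\ne c}e_{u,c'},\qquad
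\Delta(\sigma)=\E\prod_uB_u(\psi_u,\sigma)-\E\prod_uB_u(\psi'_u,\sigma).$$
We have to estimate $\Delta(1-1/q)$.

The matrix $B_u(c,\sigma)$ is affine in $\sigma$, and $B_u(c,1/q)$ does not depend on
$c$. Hence the coefficient of $(\sigma-1/q)^j$ in $\Delta$ involves only the joint laws
of $j$ leaves at a time. By \eqref{priv}, $\Delta$ vanishes to order at least $b^a$ at
$1/q$.

Let $\Omega$ be the union of the open discs with center $t$ and radius
$\rho\min(t,1-t)$, for $0<t<1$. This is a bounded convex domain. By Lemma \ref{lroom}
we have $\gamma(B_u(c,\sigma))\le1$ on $\Omega$, and therefore $\gamma(\Delta)\le2$ on
$\Omega$. Let $\varphi$ map $\Omega$ conformally onto the unit disc, with
$\varphi(1/q)=0$. The Schwarz-Pick lemma on the discs above gives
$$\frac{|\varphi'(t)|}{1-|\varphi(t)|^2}\le\frac1{\rho\min(t,1-t)}\qquad(0<t<1).$$
Integrating from $1/q$ to $1-1/q$ we find
$$|\varphi(1-1/q)|\le\tanh(2\rho^{-1}\log q)\le1-q^{-4/\rho}.$$
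The maximum principle applied to $\Delta/\varphi^{b^a}$ now yields
$$\gamma(\Delta(1-1/q))\le2\exp(-q^{a/2-4/\rho})\le2\exp(-q).\qedhere$$
\end{proof}

For the rest of this section $V=V(m,D)$ is the space of formal polynomials in $m$
variables over $\F_2$ of degree at most $D$, where $m,D\ge1$. Its dimension is
$\binom{m+D}m$. For $y\in\overline\F_2^{\,m}$ let $\mult(g,y)$ be the order of
vanishing of $g$ at $y$, with $\mult(0,y)=\infty$. For real $s$ we set
$$W_{y,s}=\{g\in V\mid\mult(g,y)\ge s\},$$
and we let $e_{y,s}$ be the partition matrix of the cosets of this subspace.

If $0<\theta\le1$, there are at most $(2e/\theta)^{\theta m}$ monomials of degree
$\le\theta m$. Counting Taylor coefficients, we get
\begin{equation}\label{codim}
{\rm codim}\,W_{y,s}\le(2e/\theta)^{\theta m}\log_2q
\qquad\text{if } y\in\F_q^m,\ s\le\theta m.
\end{equation}
The following lemma is standard. See \cite{DKSS} for Hasse derivatives.

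\begin{lem}\label{lcurve}
Let $g\in V$ and let $P:\overline\F_2\to\overline\F_2^{\,m}$ be a polynomial map of
degree $\le d$. If $\mult(g,P(u))\ge s$ for $l$ distinct values of $u$, then
$\mult(g,P(u))\ge s-dD/l$ for every $u\in\overline\F_2$.
\end{lem}

\begin{proof}
Let $g'$ be a Hasse derivative of $g$ of order $j<s-dD/l$. The polynomial $g'\circ P$
has degree $\le dD$, and it has $l$ zeros of order at least $s-j>dD/l$. So it vanishes
identically.
\end{proof}

We come to the main step. It is essential that neither the number of points nor the
error depends on $m$ or $D$.

\begin{lem}\label{lstep}
There is a random family $(Y_u)$ of $q^a$ points of $\F_q^m$ such that, for every $s$,
the matrix $F_{q,s}=\E\prod_ue_{Y_u,s}$ satisfies
$$\forall y\in\F_{q^2}^m\qquad
\gamma\big(F_{q,s}(\one-e_{y,s'})\big)\le q^{-2a-1},
\quad\text{where }s'=s-Dq^{-1/3}.$$
\end{lem}

\begin{proof}
Let $\ell=1+a\log_2q$ and $L=(2a+2)\ell$. Let $\Psi$ be a uniformly random $m$-tuple
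of polynomials over $\F_q$, in $L$ variables and of degree $\le\ell+1$. We take it
independent of the noisy sharing $(Z_u^0)$ of the zero vector, and we define
$$Y_u=\Psi(Z_u^0).$$
Fix $y$. Independently of $Z^0$, choose $x$ uniformly in
$\F_{q^2}^L\setminus\F_q^L$, and then choose $\Psi_x$ with the law of $\Psi$
conditioned on $\Psi(x)=y$. This event is not void, because some coordinate $x_j$ lies
outside $\F_q$. Given $x$, let $Z^x$ be independent of $\Psi_x$. We compare
$F=F_{q,s}$ with
$$F'=\E\prod\nolimits_ue_{\Psi_x(Z_u^0),s}\qquad\text{and}\qquad
F''=\E\prod\nolimits_ue_{\Psi_x(Z_u^x),s}.$$

First fix $Z^0$, and split the $L$ variables into $2a+2$ groups of $\ell$. Since
$2^\ell>q^a$, there is a nonzero multi-affine polynomial $H_i$ over $\F_q$, in the
variables of the $i$-th group, which vanishes at all the points $Z_u^0$. By the
Schwartz-Zippel lemma, the probability that all the $H_i$ vanish at $x$ is at most
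$2(\ell/q^2)^{2a+2}\le q^{-2a-2}$.

Suppose that $H_i(x)\ne0$. Then $H_i(z)$ and $z_jH_i(z)$ vanish at all the $Z_u^0$, and
their values at $x$ span $\F_{q^2}$ over $\F_q$. For such $Z^0$ and $x$, the vector
$\Psi(x)$ is therefore independent of $(\Psi(Z_u^0))_u$. So conditioning on
$\Psi(x)=y$ does not change the law of the latter. Hence
$$\gamma(F-F')\le2q^{-2a-2}.$$

Next fix $x$ and $\Psi_x$, and apply Lemma \ref{lhide} to the matrices
$e_{\Psi_x(z),s}$, $z\in\F_q^L$. This gives
$$\gamma(F'-F'')\le2L\exp(-q).$$

Finally consider $F''$. Each leaf of $Z^x$ is altered by the noise with probability at
most $L/q$. So, outside an event of probability at most
$q^{a}2^q(L/q)^{q/2}\le q^a\exp(-q)$, every set of $q$ sibling leaves contains at least
$q/2$ unaltered ones. Assume that this holds, and let $g\in V$ have multiplicity
$\ge s$ at all the points $\Psi_x(Z_u^x)$.

Before the noise, each inner node of the tree has the form $P(\iota)$, where $P$ is a
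polynomial map of degree $\le b$ and the children of the node are the points $P(u)$,
$u\in\F_q$. We apply Lemma \ref{lcurve} to the maps $\Psi_x\circ P$, with
$d=b(\ell+1)$ and $l=q/2$, going from the leaves to the root. Since $\Psi_x(x)=y$ we
obtain
$$\mult(g,y)\ge s-2a(\ell+1)Dq^{-1/2}\ge s'.$$
In other words $(\one-e_{y,s'})\prod_ue_{\Psi_x(Z_u^x),s}=0$ outside the exceptional
event. As $\gamma(\one-e_{y,s'})\le2$, we conclude that
$$\gamma\big(F(\one-e_{y,s'})\big)\le4q^{-2a-2}+(4L+2q^a)\exp(-q)\le q^{-2a-1}.
\qedhere$$
\end{proof}

\begin{lem}\label{ltower}
If $s=2Dq^{-1/3}$, then $\gamma(F_{q,s}-I)\le2/q$.
\end{lem}

\begin{proof}
Put $q_j=q^{2^j}$, $s_0=s$, $s_{j+1}=s_j-Dq_j^{-1/3}$ and $F_j=F_{q_j,s_j}$. All the
$s_j$ are positive. The matrix $F_{j+1}$ is an average of products of $q_j^{2a}$
matrices $e_{y,s_{j+1}}$ with $y\in\F_{q_{j+1}}^m$. So Lemma \ref{lstep} and
\eqref{tel} give $\gamma(F_j(\one-F_{j+1}))\le1/q_j$. Since $F_j$ has diagonal $1$, we
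have $F_jI=I$, and therefore
$$F_j-I=F_j(\one-F_{j+1})+F_j(F_{j+1}-I).$$
It follows that
$$\gamma(F_j-I)\le1/q_j+\gamma(F_{j+1}-I).$$
Now fix $j_0$ with $q_{j_0}>D$. A nonzero $g\in V$ cannot vanish on all of
$\F_{q_{j_0}}^m$, so $I$ is the product of the matrices $e_{y,s_{j+1}}$ over the points
$y$ of that set. For $j\ge j_0$, Lemma \ref{lstep} and \eqref{tel} give
$$\gamma(F_j-I)=\gamma(F_j(\one-I))\le q_{j_0}^mq_j^{-2a-1},$$
which tends to $0$. Hence $\gamma(F_0-I)\le\sum_j1/q_j\le2/q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\nu(k)$ be the least size of a kernel $G$ on $\F_2^k$ with $\gamma(G-I)\le1/4$.
Since $I$ is itself a kernel, $\nu(k)\le2^k$. By restriction, $\nu$ is nondecreasing.

We fix $q$ so large that $2/q\le1/4$ and that $\theta=2q^{-1/3}$ satisfies
$(2e/\theta)^\theta\le2^{1/4}$. Take $D=m$ and $s=\theta m$, so that $\dim V\ge2^m$.
The matrix $F_{q,s}$ is a convex combination of at most $q^{mq^a}=2^{Cm}$ products
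$\prod_ue_{Y_u,s}$. By \eqref{codim}, each product is the partition matrix of the
cosets of a subspace of codimension at most $q^a2^{m/4}\log_2q$. For large $m$ this is
at most $k'=2^{\lfloor m/3\rfloor}$. So each product is a linear pull-back of the
identity on $\F_2^{k'}$, and it is within $1/4$ of a kernel of size $\le\nu(k')$.

Substituting these kernels and using Lemma \ref{ltower}, we obtain a kernel $G$ on $V$
of size $\le2^{Cm}\nu(k')$ with $\gamma(G-I)\le1/2$. For any kernel we have
$G^j-I=(G-I)^j$. Taking $j=2$ we find, for all large $m$,
$$\log_2\nu(2^m)\le2Cm+2\log_2\nu(2^{\lfloor m/3\rfloor}).$$
By induction $\log_2\nu(2^m)=O(m)$, so that $\nu(k)\le k^{C'}$ for all $k\ge2$.
To reach the accuracy $\vp$ we raise a kernel of size $\nu(k)$ to the power
$\lceil\log_4(1/\vp)\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Apply Theorem \ref{t2} with $\vp=1/(2K)$ and $k=\lfloor n^{1/(C_p\log2K)}\rfloor$.
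The kernel obtained is $K$-admissible and has rank $\le n$. By Lemma \ref{ltrace},
$U_p(n,K)\ge2^k/(2K)$.
\end{proof}

\begin{rem}
Let $N=2^k$. The proof gives a subspace of $\ell_p^N$, spanned by
$(\log_2N)^{C_p\log2K}$ Walsh functions, on which no operator of norm $\le K$ and rank
$<N/(2K)$ is the identity. Since the trace of a projection is its rank, every
$K$-complemented subspace of $\ell_p^N$ containing it has dimension at least $N/2$.
\end{rem}

\section{Norms close to one}\label{s2}

In this section we show that the exponent can be brought arbitrarily close to $1$.

\begin{thm}\label{t3}
For any $0<\eta<1$ there is $K>1$ such that $U_p(n,K)\ge\exp(n^{1-\eta})$ for all
large $n$. More precisely, for all large $n$ there is a $K$-admissible matrix of rank
$\le n$, with diagonal $\tau$ independent of $n$, on a set $V$ with
$|V|\ge2K\exp(n^{1-\eta})$.
\end{thm}

The point is that an operator of norm close to $1$ which fixes $1,\chi_1,\chi_2$ nearly
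fixes $\chi_1\chi_2$. So products of boundedly many characters need not be counted in
the rank. We use this in the following dual form.

\begin{lem}\label{lprod}
There are $\delta_0,C_0>0$ such that for any two characters $\chi_1,\chi_2$
$$\gamma\Big(\one+\delta_0\Big[(\one-\chi_1\chi_2)
-C_0\Big(\one-\frac{\chi_1+\chi_2}2\Big)\Big]\Big)\le1.$$
\end{lem}

\begin{proof}
By pull-back we may assume that $\chi_1,\chi_2$ are the two coordinate characters of
$\F_2^2$. For small real $c$ consider the positive function
$f=1+(\chi_1+\chi_2)/4+c\chi_1\chi_2$. The matrix
$$M(v,w)=\|f\|_p^{-p}\,\E_x\,f(v+x)f(w+x)^{p-1}
=\|f\|_p^{-p}\sum\nolimits_\chi\widehat f(\chi)\,\widehat{f^{p-1}}(\chi)\,\chi(v+w)$$
has diagonal $1$, and $\gamma(M)\le1$. When $c=0$, the Fourier coefficients of
$f^{p-1}$ at $\chi_1$ and $\chi_2$ are positive. Its coefficient at $\chi_1\chi_2$ is
$\frac14\big((3/2)^{p-1}-2+(1/2)^{p-1}\big)$, which is nonzero because $p\ne2$. We
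choose $c$ small and of the opposite sign. Then
$M=w_0\one+w_1(\chi_1+\chi_2)-\delta_0\chi_1\chi_2$ with $w_1,\delta_0>0$ and
$w_0+2w_1-\delta_0=1$. This is the required matrix, with $C_0=2w_1/\delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $q$ be a large power of $4$ and put $Q=q^3$. We take $D=\lfloor qm/\log q\rfloor$,
$V=V(m,D)$ and $F=F_{Q,2D/q}$. By Lemma \ref{ltower}, $\gamma(F-I)\le1/8$. For
$z\in\F_q^m$ we write $W_z=W_{z,4D/q}$ and $e_z=e_{z,4D/q}$. Let $W_z^\perp$ be the
group of characters trivial on $W_z$, so that $e_z$ is the average of $W_z^\perp$.

Every $y\in\F_Q^m$ is a value of a polynomial map of degree $\le2$ with coefficients in
$\F_q$. By Lemma \ref{lcurve}, $W_{y,2D/q}$ contains the intersection of $q$ of the
spaces $W_z$. Thus $F$ is a kernel, and each of its characters can be written as
$$\chi=\chi_1\cdots\chi_t,\qquad t=qQ^a,\qquad\chi_i\in W_{z_i}^\perp .$$
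Put $J=1+\log_2t$. For $0\le j<J$, let $G_j$ be the kernel obtained from $F$ by
replacing each $\chi$ by the average of the $2^j$ products of consecutive blocks of
$t/2^j$ factors. In particular $G_0=F$. Let $G_J$ be obtained from $G_{J-1}$ by
replacing each $\chi_i$ by $e_{z_i}$. Note that $\chi_i=\chi'\cdot(\chi'\chi_i)$, and
that both factors are uniform in $W_{z_i}^\perp$ when $\chi'$ is. So, averaging Lemma
\ref{lprod}, we get
$$\gamma\big(\one+\delta_0[(\one-G_j)-C_0(\one-G_{j+1})]\big)\le1\qquad(0\le j<J).$$
The convex combination of these matrices with weights proportional to $C_0^j$
telescopes. With $B=C_0^J$ and $\lambda=\delta_0^{-1}\sum_{j<J}C_0^j$ we obtain
\begin{equation}\label{gap}
\gamma\big((1+\lambda)\one-B(\one-G_J)-F\big)\le\lambda .
\end{equation}
Here $\lambda$ does not depend on $m$, and $B\le q^{O(1)}$.

The matrix $G_J$ is a convex combination of the $q^m$ matrices $e_z$. By \eqref{codim}
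with $\theta=4/\log q$, for large $m$ each $W_z$ has codimension at most
$\exp(Cm\log\log q/\log q)$. Here and below $C$ depends only on $p$. By Theorem
\ref{t2}, each $e_z$ is within $1/(8+8B)$ of a kernel of size $\le(\log q)^{Cm}$.
Let $G'$ be the result of substituting these kernels in $G_J$, and set
$$G=(1+\lambda)\one-B(\one-G').$$
The diagonal of $G$ is $\tau=1+\lambda$, and \eqref{gap} gives
$\gamma(G-I)\le\lambda+1/4$. Hence $G$ is $K$-admissible for $K=1+1/(4\lambda+1)$.
Moreover
$${\rm rank}\,G\le1+\big(q(\log q)^C\big)^m,\qquad
\log_2|V|=\binom{m+D}m\ge(q/\log q)^m .$$
We fix $q$ such that $q/\log q>(q(\log q)^C)^{1-\eta}$. Given $n$, we take the largest
$m$ for which the bound on the rank is at most $n$. Then $|V|\ge2K\exp(n^{1-\eta})$ for
large $n$, and Lemma \ref{ltrace} completes the proof.
\end{proof}

\section{Covering the subspaces of quotients}\label{s3}

We return to the Banach-Mazur compactum. The lower bounds below hold even if the
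centers of the balls are allowed to be anywhere in $\mathcal B_n$.

\begin{thm}\label{t4}
There is $c_p>0$ such that for any $r>1$ and any $n\ge n_0(p,r)$
$$N(SQ_n(L_p),r)\ge\exp\exp\big(n^{c_p/\log(2r)}\big).$$
Moreover, for any $0<\eta<1$ there is $r>1$ such that
$N(SQ_n(L_p),r)\ge\exp\exp(n^{1-\eta})$ for all large $n$.
\end{thm}

\begin{lem}\label{lcount}
Let $0<r\kappa_1<\kappa_2\le\kappa_3$ with $r>1$, and let $H$ be a vector space spanned
by $(g_v)_{v\in V}$. Suppose that for each $A\subset V$ we have an $n$-dimensional
normed space $E_A\supset H$ in which
$$\|g_v\|_A\le\kappa_1\quad(v\notin A),\qquad
\kappa_2\le\|g_v\|_A\le\kappa_3\quad(v\in A).$$
Then at least $2^{|V|}C^{-n^2}$ balls of radius $r$ are needed to cover the spaces
$E_A$, where $C$ depends only on $r,\kappa_1,\kappa_2,\kappa_3$.
\end{lem}

\begin{proof}
If $E_A$ lies in the ball with center $E$, there is $u_A:H\to E$ such that
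$\|x\|_A\le\|u_Ax\|\le r\|x\|_A$. We equip the linear maps from $H$ to $E$ with the
norm $\max_v\|ug_v\|$. The maps $u_A$ have norm $\le r\kappa_3$, and their mutual
distances are at least $\kappa_2-r\kappa_1$. They lie in a space of real dimension
$\le2n^2$, so by comparing volumes there are at most $C^{n^2}$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Let $G$ be $r$-admissible, with diagonal $\tau$ and rank $\le n$. Let $g_v$ be its rows
and let $H$ be their span. Given $A\subset V$, put $\omega_v=4r$ for $v\in A$ and
$\omega_v=1$ otherwise. Multiplying the $(v,w)$ entry by $\omega_w/\omega_v$ leaves $I$
unchanged, and it multiplies $\gamma(G-I)$ by at most $4r$. Since
$1+4r\gamma(G-I)\le4\tau-1$, we can write
$$G(v,w)\,\omega_w/\omega_v=\int\alpha_v\beta_w\,d\mu,\qquad
\|\alpha_v\|_p\le4\tau-1/2,\qquad\|\beta_w\|_{p'}\le1.$$
For $x\in H$ we define
$$\|x\|_A=\inf\Big\{\|f\|_p\ \Big|\ \int f\beta_w\,d\mu=\omega_wx(w)
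\text{ for all }w\in V\Big\}.$$
We have $\|x\|_A\ge\max_w\omega_w|x(w)|$. Together with the choice
$f=\omega_v\alpha_v$ this gives
$$\tau\omega_v\le\|g_v\|_A\le(4\tau-1/2)\omega_v .$$
With this norm $H$ is a quotient of a subspace of a complex $\ell_p^m$, and hence a
subspace of a quotient of $L_p$. (In the real case we use that complex $\ell_p^m$
embeds isometrically in real $L_p$.) Let $E_A$ be the $\ell_p$-sum of this space and
$\ell_p^{n-\dim H}$. Lemma \ref{lcount} applies with $\kappa_1=4\tau-1/2$,
$\kappa_2=4r\tau$ and $\kappa_3=16r\tau$. So
$$N(SQ_n(L_p),r)\ge2^{|V|}C(r,\tau)^{-n^2}.$$
It remains to take for $G$ the kernel used in the proof of Theorem \ref{t1}, or the
matrix given by Theorem \ref{t3} for $\eta/2$.
\end{proof}

\begin{rem}
Suppose that $X$ fails type $2-\vp$ or cotype $2+\vp$ for some $\vp>0$. By the
Maurey-Pisier theorem \cite{MP}, $\ell_p$ is finitely representable in $X$ for some
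$1\le p\le\infty$ with $p\ne2$. Then $SQ_n(L_p)$ lies in the closure of $SQ_n(X)$, and
for $p=1$ or $\infty$ this closure is all of $\mathcal B_n$. So both assertions of
Theorem \ref{t4} hold for $SQ_n(X)$, with constants depending on $X$.
\end{rem}

\begin{rem}
The embedding theorems of \cite{BLM} have no analogue for subspaces of quotients. If
$\dim Z=m$, two applications of \cite[Lemma 1.2]{P2}, the second one to the duals, give
$N(SQ_n(Z),10)\le(Cm)^{3m^2}$. Suppose that every space in $SQ_n(L_p)$ is
$r$-isomorphic to a subspace of a quotient of $Z$. Then Theorem \ref{t4} forces
$m\ge\exp(n^c)$ for large $n$, with $c=c(p,r)>0$.
\end{rem}

\begin{rem}
We now give the superreflexive example mentioned in the introduction. Fix an integer
$l\ge1$. For large $n$ there is a set $V$ of at least $\exp(c_ln)$ unit vectors in
$\ell_2^n$ whose mutual inner products have modulus $\le1/(2l)$ (see
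\cite[\S1]{P2}). For $A\subset V$ let $E_A$ be the $n$-dimensional space with norm
$$\|x\|_A^4=\frac8l\|x\|_2^4+\max_{S\subset A,\ |S|\le l}\ \sum_{v\in S}|\langle x,v\rangle|^4 .$$
If $S\subset A$ and $|S|\le2l$, the Gram matrix of $S$ has norm $\le2$, so
$\sum_{v\in S}|\langle x,v\rangle|^2\le2\|x\|_2^2$. In
$\sum_{v\in S}|\langle x,v\rangle|^4$, the terms other than the $l$ largest therefore
add up to at most $4\|x\|_2^4/l$. Hence
$$\frac8l\|x\|_2^4+\sum_{v\in S}|\langle x,v\rangle|^4\le\frac32\|x\|_A^4 .$$
The left side is the fourth power of the norm of a subspace of $L_4$. Given $x$ and
$y$, we take for $S$ the union of the maximizing sets for $x+y$ and $x-y$. Clarkson's
inequality then gives
$$\|x+y\|_A^4+\|x-y\|_A^4\le12\,(\|x\|_A^4+\|y\|_A^4).$$
This inequality passes to the $\ell_4$-sum $X$ of the spaces $E_A$ over all $l,n,A$.
Since $12<2^4$, the space $X$ is uniformly non-square. It is therefore superreflexive
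\cite{Ja}, and it has nontrivial type and finite cotype.

On the other hand $\|v\|_A^4\le9/l$ for $v\in V\setminus A$, and $1\le\|v\|_A^4\le10$
for $v\in A$. Given $r>1$ we choose $l>9r^4$. Lemma \ref{lcount} shows that
$\log\log N(S_n(X),r)\ge c_rn$ for all large $n$. So neither of the two $o(n)$
conditions of \cite{P2} follows from superreflexivity.
\end{rem}

Our results stop short of the exponent $1$ for any fixed $K>1$ or $r>1$. In particular
they do not decide the $o(n)$ condition of \cite{P2} for $SQ_n(L_p)$.

\medskip
\noindent{\bf Problem.} Is there $K>1$ such that $\log U_p(n,K)$ is of order $n$?
For large $K$, is $1/\log K$ the correct order of the limits in \eqref{eq0}?

\section{Why multiplicities?}\label{s4}

The comments in this section are informal and are not used above.

If $\gamma$ is replaced by the largest modulus of an entry, then $O(k/\vp^2)$ random
characters prove Theorem \ref{t2}. For $1<p<\infty$ a random choice fails. A random
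set of $k^C$ characters of $\F_2^k$ typically satisfies no relation of bounded length.
By Khintchine's inequality its span is then complemented, with a constant depending
only on $p$. So the characters must satisfy many short relations.

Values of polynomials satisfy such relations, but only when the degree is bounded. If
we use values alone, that is $s\le1$ in Lemma \ref{ltower}, then $D\le q^{1/3}/2$ and
$\dim V$ is a power of $m$, while the size is exponential in $m$. This gives only lower
bounds of the form $\exp((\log n)^A)$.

With derivatives, a bounded number of points suffices even when $D$ is proportional to
$m$, so that $\dim V$ is exponential in $m$. The price is the loss of a fraction of the
order of vanishing at each use of Lemma \ref{lstep}. Passing to larger and larger
fields makes both these losses and the errors summable. The larger fields appear only
in the estimate of $\gamma(F_{q,s}-I)$, so they add nothing to the rank.

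\end{document}
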